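# The minimal triangulations of algebraic sets can be doubly exponential

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* 14P10, 14P25, 32S60, 68W30.

*Key words and phrases.* Triangulation, semi-algebraic set, Whitney stratification, topological type, Mayr-Meyer ideals.

Compact semi-algebraic sets can be triangulated (Łojasiewicz [L]). Say that a set has *format* $(k,s,d)$ if it lies in $\mathbb R^k$ and is given by a Boolean combination of sign conditions on at most $s$ polynomials of degree at most $d$. For a compact set of this format, cylindrical algebraic decomposition produces a triangulation with $(sd)^{2^{O(k)}}$ simplices (see [SS], [BPR]). Davenport and Heintz [DH] and Weispfenning [We] proved that real quantifier elimination is doubly exponential, and the same holds for cylindrical decomposition ([DH], [BD]). These lower bounds do not apply to triangulations: a cylindrical decomposition has to account for the projections of a set, and a triangulation does not.

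It is a long-standing problem whether one can triangulate with singly exponential complexity $(sd)^{k^{O(1)}}$ (see [B], [BK]). Several weaker goals have been reached.

- Chazelle, Edelsbrunner, Guibas and Sharir [CEGS] decomposed $\mathbb R^k$, for fixed $k$ and $d$, into $s^{O(k)}$ sign-invariant cells, which need not form a complex.
- Basu and Karisani [BK] constructed a simplicial complex of singly exponential size that has the homology of the given set up to any fixed degree.
- Basu and Vorobjov [BV] proved that the fibers of a semi-algebraic map have singly exponentially many homotopy types. They conjectured the same for homeomorphism types, for which Hardt's theorem [H] gives a doubly exponential bound.

The earlier lower bounds for triangulations that we know of are singly exponential. The closest work is that of Kerber and Sagraloff [KS] on complexes isotopic to a real hypersurface of degree $d$. There the exponent of $d$ is linear in $k$ in the lower bounds and exponential in $k$ in the upper bounds. For Whitney stratifications, doubly exponential upper bounds are in [MR] and [R].

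This paper shows that triangulations of singly exponential size do not exist in general, and that the conjecture on homeomorphism types is false. Both fail for the zero set of one real polynomial of degree four, and for complex projective hypersurfaces. The triangulating homeomorphism is not assumed to be semi-algebraic.

One motivation is Swanson's study [S] of the Mayr-Meyer ideals [MM]. These ideals are built in levels, and each level squares a degree. Swanson showed that their minimal components are few and simple, and that the doubly exponential behavior is carried by the embedded primes. One of her tools is to alternate two operations, taking the colon by a variable and adding a variable.

We obtain a similar picture for reduced sets. Two analogous operations are removing a hyperplane and taking the closure, and intersecting with a hyperplane. We construct a hypersurface with few and simple components, in which these operations reach a doubly exponential number of points. The points play the part of the embedded primes, and they are visible in the topology. The squaring is done by composing a graph with itself, as in [DH] and [BD]. The new step is that a closure performs the projection which the composition requires.

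We now define the hypersurfaces. Let $K$ be $\mathbb R$ or $\mathbb C$, with the Euclidean topology. Let $n,d\ge1$, and let $\Phi$ be a finite non-empty set of polynomials of degree $d$ in $K[y]$. Set $N=2n+1$. The coordinates on $K^N$ are $u_0$ in level $0$, and $u_r,w_r$ in level $r$ for $r=1,\dots,n$. Set $w_0=1$. For $f\in\Phi$ define
$$
h^f_{ij}=w_i^d\bigl(u_j-w_jf(u_i/w_i)\bigr),\qquad H_{ij}=\bigcup_{f\in\Phi}V(h^f_{ij}),
$$
where one of $i,j$ equals $n$ and the other lies in $\{0,\dots,n-1\}$. Each $h^f_{ij}$ is a polynomial of degree at most $d+1$. The $4n$ *basic sets* are
$$
V(u_r),\quad V(w_r),\quad H_{r-1,n},\quad H_{n,r-1},\qquad r=1,\dots,n,
$$
and $H(n,\Phi)$ is their union. When $n=1$ this is a family of concurrent lines with parameter $u_0$, like Whitney's example in [Wh].

Let $A_1,\dots,A_m$ be closed subsets of a topological space $T$. A set is *derived* from them if it equals $\tau(A_1,\dots,A_m)$ for some expression $\tau$ built from union, intersection, difference and closure. A finite partition of $T$ satisfies the *frontier condition* if the closure of each piece is a union of pieces. An *isotopy* of $T$ is a continuous family of homeomorphisms $\varphi_t:T\to T$, $0\le t\le1$, with $\varphi_0$ the identity. A point is *rigid* if every isotopy fixes it at all times.

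We need four elementary observations.

**Facts:**

**0.1:** A homeomorphism that takes each $A_i$ onto $A_i'$ takes $\tau(A_1,\dots,A_m)$ onto $\tau(A_1',\dots,A_m')$. Evaluating $\tau$ commutes with restriction to an open subset of $T$. The value is unchanged if $T$ is replaced by a closed subset containing all the $A_i$.

**0.2:** If a finite partition of $T$ satisfies the frontier condition and each $A_i$ is a union of pieces, then every derived set is a union of pieces.

**0.3:** Let $T$ be a compact metric space. A point that has an open neighborhood homeomorphic to a product $\mathbb R\times W$ is not rigid. Indeed, write the point as $(0,z_0)$, and choose a continuous $\chi:W\to[0,1]$ with compact support and $\chi(z_0)=1$. Then
$$
\varphi_t(a,z)=\bigl(a+\tfrac t2\,\chi(z)\max\{0,1-|a|\},\ z\bigr),
$$
extended by the identity, is an isotopy that moves the point.

It follows that a rigid point is a vertex of every triangulation of $T$. Likewise, by Thom-Mather local triviality ([GM, Part I, 1.4]), a point on an $i$-dimensional stratum of a Whitney stratification has a neighborhood of the form $\mathbb R^i\times W$. So a rigid point lies on a zero-dimensional stratum of every Whitney stratification of $T$.

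**0.4:** Adding a new variable $z$ together with an equation $z=g$, where $g$ is a polynomial in the old variables, does not change the homeomorphism type of an algebraic set. (This is the geometric form of [S, Fact 0.3].)

There are three sections. Section 1 computes derived sets of $H(n,\Phi)$, level by level. Section 2 treats complex hypersurfaces: their stratifications (Theorem 2.1), triangulations (Theorem 2.3) and homeomorphism types (Theorem 2.4). Section 3 treats real algebraic sets. It proves lower bounds of the form $(sd)^{2^{\Omega(k)}}$, which is the form of the known upper bounds (Theorem 3.3), and then reduces to one equation of degree four (Theorem 3.4).

## 1. The derived sets and their levels

For $r=0,\dots,n$ set
$$
L_r=\{\,w_1\cdots w_r\ne0,\ \ u_i=w_i=0\text{ for all }i>r\,\}\subseteq K^N.
$$
Thus $L_n$ is open and $L_0$ is the $u_0$-axis. For $r<n$, the set $L_r$ is derived from the hyperplanes $V(u_i),V(w_i)$, $i\ge1$.

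The functions $y_i=u_i/w_i$, $0\le i\le r$, are defined on $L_r$. For $0\le i,j\le r$ and a finite set $\Psi\subseteq K[y]$, define
$$
G_r^{ij}(\Psi)=\{\,p\in L_r\mid y_j(p)=g(y_i(p))\text{ for some }g\in\Psi\,\}.
$$
The case $i=j$ is allowed. Write $\Psi'\circ\Psi$ for the set of all $g'\circ g$ with $g'\in\Psi'$ and $g\in\Psi$, and write $\Phi^e$ for the set of all $e$-fold composites of elements of $\Phi$.

**Lemma 1.1:** *Let $1\le r\le n$ and $0\le i,j<r$. Then*
$$
\overline{G_r^{ir}(\Psi)\cap G_r^{rj}(\Psi')}\ \cap\ L_{r-1}=G_{r-1}^{ij}(\Psi'\circ\Psi).
$$

*Proof:* Set $S=G_r^{ir}(\Psi)\cap G_r^{rj}(\Psi')$. Let $\Gamma\subseteq K^2$ be the union of the graphs of the elements of $\Psi'\circ\Psi$. This is a closed set. The map $(y_i,y_j)$ is continuous on the open set $\{w_1\cdots w_{r-1}\ne0\}$, which contains $L_r$ and $L_{r-1}$. It sends $S$ into $\Gamma$, so it also sends $\overline S\cap L_{r-1}$ into $\Gamma$. This proves one inclusion.

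Conversely, let $p\in L_{r-1}$ satisfy $y_j(p)=g'(g(y_i(p)))$, with $g\in\Psi$ and $g'\in\Psi'$. For $\varepsilon\ne0$, let $p_\varepsilon$ agree with $p$ outside of level $r$, and let its level $r$ coordinates be
$$
u_r=\varepsilon\,g(y_i(p)),\qquad w_r=\varepsilon.
$$
Then $p_\varepsilon\in S$, and $p_\varepsilon\to p$ as $\varepsilon\to0$. ∎

For $g\in K[y]$ set $F_g=\{(y,0,\dots,0)\mid g(y)=y\}$, and set
$$
F=F(n,\Phi)=\bigcup_{g\in\Phi^{2^n}}F_g.
$$

**Proposition 1.2:**

1. *The set $F$ is derived from the $4n$ basic sets, by an expression whose last operation is intersection with $L_0=\bigcap_{r=1}^n\bigl(V(u_r)\cap V(w_r)\bigr)$.*
2. *For each $g\in\Phi^{2^n}$, the set $F_g$ is derived from the $V(u_r)$ and $V(w_r)$, $r\ge1$, and the $V(h^f_{ij})$.*

*Proof:* On $L_n$, the equation $h^f_{ij}=0$ says that $y_j=f(y_i)$. Hence for $i<n$, the sets $G_n^{in}(\Phi)$ and $G_n^{ni}(\Phi)$ are obtained from $H_{in}$ and $H_{ni}$ by removing the hyperplanes $V(w_r)$. So they are derived.

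Suppose that $1\le r\le n$, and that $G_r^{ir}(\Phi^{2^{n-r}})$ and $G_r^{ri}(\Phi^{2^{n-r}})$ are derived for all $i<r$. By Lemma 1.1, the sets $G_{r-1}^{ij}(\Phi^{2^{n-r+1}})$ are derived for all $i,j\le r-1$. These include the sets needed for the next step. The last step gives $G_0^{00}(\Phi^{2^n})=F$. This proves (1).

For (2), run the same induction on the sets $G_r^{ij}(\{g\})$ with $g\in\Phi^{2^{n-r}}$. It starts from the $V(h^f_{ij})$, and it continues because each element of $\Phi^{2e}$ is a composite of two elements of $\Phi^e$. ∎

The table shows the descent for $\Phi=\{y^d\}$, where all the equations are binomial:

| set | dimension | equation of a derived set in it |
|---|---|---|
| $L_n$ | $2n+1$ | $y_n=y_i^d$, or $y_i=y_n^d$ |
| $L_{n-1}$ | $2n-1$ | $y_j=y_i^{d^2}$ |
| $L_r$ | $2r+1$ | $y_j=y_i^{d^{2^{n-r}}}$ |
| $L_0$ | $1$ | $y_0=y_0^{d^{2^n}}$ |

Three choices of $\Phi$ will be used.

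**Lemma 1.3:**

1. *If $K=\mathbb C$, $d\ge2$ and $\Phi=\{y^d\}$, then $F$ has exactly $d^{2^n}$ points.*
2. *If $\Phi=\{3y-1,3y+1\}$, then each $F_g$ with $g\in\Phi^{2^n}$ is one point. The set $F$ has exactly $2^{2^n}$ points, all with $|u_0|\le1/2$.*
3. *For all $s,d\ge1$ there is a set $\Phi$ of $s$ real polynomials of degree $d$ such that $F$ is finite and has at least $(sd)^{2^n}$ real points with $|u_0|<1$.*

*Proof:* Set $e=2^n$. Part (1) holds because $y^{d^e}-y$ has simple roots.

In (2), the composites are $3^ey+a$ with $a=\sum_{l=0}^{e-1}\pm3^l$. These $2^e$ values of $a$ are distinct and satisfy $|a|\le(3^e-1)/2$. The fixed point is $-a/(3^e-1)$.

For (3), choose pairwise disjoint closed intervals $J_{ab}\subseteq(-1,1)$ of positive length, for $1\le a\le s$ and $1\le b\le d$. Let $c_{ab}$ be the midpoint of $J_{ab}$, and let $\Phi$ consist of the polynomials
$$
f_a=C\prod_{b=1}^d(y-c_{ab}).
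$$
The product has opposite signs at the two ends of $J_{ab}$. So we can fix $C>1$ with $f_a(J_{ab})\supseteq[-1,1]$ for all $a,b$. Every composite has degree at least two or slope $C^e>1$, so $F$ is finite.

Take any sequence $(a_1,b_1),\dots,(a_e,b_e)$, and set $g_l=f_{a_l}\circ\dots\circ f_{a_1}$. If the image of a compact interval under a continuous function contains a compact interval $I$, then some closed subinterval has image exactly $I$. Applying this $e$ times, starting from the end of the sequence, gives a closed interval $J\subseteq J_{a_1b_1}$ with
$$
g_l(J)\subseteq J_{a_{l+1}b_{l+1}}\ \text{ for }1\le l<e,\qquad g_e(J)=[-1,1].
$$
By the intermediate value theorem, $g_e$ has a fixed point $y\in J$. As the intervals are disjoint, $y$ determines $(a_1,b_1)$, then $g_1(y)$ determines $(a_2,b_2)$, and so on. Thus the $(sd)^e$ sequences give distinct points. ∎

This already shows that the decompositions in [CEGS] cannot be made into complexes of singly exponential size, even for quadrics (take $d=1$):

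**Proposition 1.4:** *Let $\Phi$ be as in Lemma 1.3 (3). Consider a partition of $\mathbb R^{2n+1}$ into finitely many connected sets, on each of which the $2n(s+1)$ polynomials $u_r$, $w_r$ $(r\ge1)$ and $h^f_{ij}$ have constant sign. If the partition satisfies the frontier condition, then at least $(sd)^{2^n}$ of its pieces are points.*

*Proof:* The basic sets are unions of pieces. By Proposition 1.2 and Fact 0.2, so is the finite set $F$. A connected piece inside $F$ is a point. ∎

## 2. Complex hypersurfaces can have doubly exponential stratifications

In this section $K=\mathbb C$. A *stratification* of a variety is a finite partition into connected smooth locally closed subvarieties that satisfies the frontier condition. The connected components of the strata of any algebraic Whitney stratification form such a partition ([GWPL, Chapter II, Section 5]).

For $d\ge2$, the hypersurface $H(n,\{y^d\})$ has degree $2n(d+2)$. Its irreducible components are the $4n$ basic sets, given by
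$$
u_r,\quad w_r,\quad u_nw_i^d-w_nu_i^d,\quad u_iw_n^d-w_iu_n^d\qquad(1\le r\le n,\ \ 0\le i<n).
$$

**Theorem 2.1:** *For $d\ge2$, every stratification of $H(n,\{y^d\})\subseteq\mathbb C^{2n+1}$ has at least $d^{2^n}$ zero-dimensional strata.*

*Proof:* Let $A$ be an irreducible component. Some stratum contains a dense subset of $A$. The closure of this stratum is irreducible and contains $A$, so it equals $A$. Thus each basic set is a union of strata. By Proposition 1.2 and Fact 0.2, so is $F$. Now apply Lemma 1.3 (1). ∎

To pass from stratifications to topology we use that irreducible components are topological invariants. This is well known (see Gau and Lipman [GL]), and we include a proof in the case needed.

**Lemma 2.2:** *Let $Y,Y'\subseteq\mathbb{CP}^N$ be hypersurfaces. Every homeomorphism $Y\to Y'$ takes irreducible components onto irreducible components. Every isotopy of $Y$ preserves each irreducible component.*

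*Proof:* Set $e=2N-2$. The fundamental classes of the irreducible components $Y_i$ form a basis of $H_e(Y;\mathbb Q)$ ([F, Lemma 19.1.1]). Define the support of a class to be the closure of the set of those $x$ for which the class has non-zero image in $H_e(Y,Y\setminus\{x\};\mathbb Q)$.

Let $\alpha=\sum a_i[Y_i]$. The image of $\alpha$ is zero at each point outside $\bigcup_{a_i\ne0}Y_i$. At a smooth point of $Y$ that lies on $Y_i$, the image is $a_i$ times a generator, and such points are dense in $Y_i$. So the support of $\alpha$ is $\bigcup_{a_i\ne0}Y_i$.

Thus the components are the minimal non-empty supports, which proves the first statement. The maps in an isotopy act trivially on homology, so they preserve the support of each $[Y_i]$. ∎

For a hypersurface $H\subseteq\mathbb C^N$, let $H^+\subseteq\mathbb{CP}^N$ be the union of $H$ and the hyperplane at infinity.

**Theorem 2.3:** *For $d\ge2$, the hypersurface $H(n,\{y^d\})^+\subseteq\mathbb{CP}^{2n+1}$ has degree $2n(d+2)+1$, and every simplicial complex homeomorphic to it has at least $d^{2^n}$ vertices.*

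*Proof:* By Lemma 2.2, an isotopy preserves the hyperplane at infinity, and it restricts to an isotopy of $H(n,\{y^d\})$ that preserves each basic set. By Proposition 1.2 and Fact 0.1 it preserves $F$. As $F$ is finite, the isotopy fixes $F$ pointwise. So the $d^{2^n}$ points of $F$ are rigid, and Fact 0.3 applies. ∎

**Theorem 2.4:** *Let $H=H(n,\{3y-1,3y+1\})$, and for $\lambda\in\mathbb C$ let*
$$
Y_\lambda=\bigl(H\cup V(u_0-\lambda)\bigr)^+\subseteq\mathbb{CP}^{2n+1}.
$$
*These hypersurfaces have degree $10n+2$, and they have at least $2^{2^n}/(6n+2)!$ homeomorphism types.*

*Proof:* The irreducible components of $Y_\lambda$ are $2n+2$ hyperplanes and $4n$ quadrics. Number them in the same way for all $\lambda$. By Lemma 2.2, a homeomorphism $Y_\lambda\to Y_\mu$ induces a permutation of the $6n+2$ labels.

Let $\Lambda$ be the set of the $2^{2^n}$ values of $u_0$ on $F$, and let $\lambda,\mu\in\Lambda$. Suppose that $\varphi:Y_\lambda\to Y_\mu$ induces the identity permutation. Then $\varphi$ restricts to a homeomorphism of $H$ that preserves each $V(u_r)$, $V(w_r)$ and $V(h^f_{ij})$. By Proposition 1.2 (2) it preserves each $F_g$, so by Lemma 1.3 (2) it fixes the point $(\lambda,0,\dots,0)$. It also takes $V(u_0-\lambda)$ onto $V(u_0-\mu)$. Hence $\lambda=\mu$.

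Now fix $\nu\in\Lambda$. For every $\lambda\in\Lambda$ with $Y_\lambda$ homeomorphic to $Y_\nu$, choose a homeomorphism $\varphi_\lambda:Y_\lambda\to Y_\nu$. If $\varphi_\lambda$ and $\varphi_\mu$ induce the same permutation, then $\varphi_\mu^{-1}\varphi_\lambda$ induces the identity, so $\lambda=\mu$. Thus each homeomorphism type occurs for at most $(6n+2)!$ elements of $\Lambda$. ∎

## 3. The doubly exponential bounds for real sets are necessary

In this section $K=\mathbb R$. Homeomorphisms of real algebraic sets need not respect irreducible components. We therefore attach a marker to each basic set, by which a homeomorphism can recognize it.

Let $Q$ be the unit sphere in $\mathbb R^{N+1}$, and fix $m\ge1$. In $\mathbb R^3$, with coordinates $v_1,v_2,v_3$, define
$$
\begin{aligned}
\Sigma_0&:\ (v_1+1)^2+v_2^2+v_3^2=1,\\
\Sigma_i&:\ (v_1-4i-1)^2+v_2^2+v_3^2=1,&&i=1,\dots,m,\\
C_i&:\ v_1^2+v_2^2=4iv_1,\quad v_3=0,&&i=1,\dots,m.
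\end{aligned}
$$
The spheres are pairwise disjoint. Any two of the circles meet only at the origin $o$. The circle $C_i$ meets $\Sigma_0$ only at $o$, meets $\Sigma_i$ only at $o_i=(4i,0,0)$, and misses the other spheres.

For a list $A=(A_1,\dots,A_m)$ of closed subsets of $Q$ with $A_1=Q$, set
$$
X(A)=\bigcup_{i=0}^m(Q\times\Sigma_i)\ \cup\ \bigcup_{i=1}^m(A_i\times C_i)\ \subseteq\ \mathbb R^{N+4}.
$$
We call $Q\times\Sigma_i$ the $i$th *plate*.

**Lemma 3.1:** *Every homeomorphism $\varphi:X(A)\to X(A')$ permutes the plates. If it preserves each plate, then it restricts to a homeomorphism of $Q=Q\times\{o\}$ that takes each $A_i$ onto $A_i'$. Every isotopy of $X(A)$ preserves each plate.*

*Proof:* Let $P$ be the union of the plates. The points of $P$ that lie in no $Q\times C_i$ are dense in $P$, and they have neighborhoods in $X(A)$ homeomorphic to $\mathbb R^{N+2}$. A point outside $P$ has a neighborhood contained in one of the $(N+1)$-dimensional manifolds $Q\times C_i$. By invariance of domain, it has no neighborhood homeomorphic to $\mathbb R^{N+2}$.

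Thus $P$ is the closure of the set of points with such neighborhoods, and $\varphi(P)=P$. The plates are the connected components of $P$. This proves the first statement. The last one follows, because the path of a point of $P$ under an isotopy stays in $P$.

The complement $X(A)\setminus P$ is the disjoint union of the sets
$$
B_i=A_i\times(C_i\setminus\{o,o_i\}),
$$
each of which is open and closed in it. A connected component of $B_i$ contains $\{a\}\times I$ for some $a\in A_i$ and some open arc $I$ from $o$ to $o_i$. So its closure meets plates $0$ and $i$, and it meets no other plate. Hence $B_i$ is the union of those components of $X(A)\setminus P$ whose closures meet plate $i$.

If $\varphi$ preserves each plate, it therefore takes $B_i$ onto the corresponding set $B_i'$. Since
$$
\overline{B_i}\cap(Q\times\Sigma_0)=A_i\times\{o\},
$$
it takes $A_i\times\{o\}$ onto $A_i'\times\{o\}$. The case $i=1$ shows that it preserves $Q\times\{o\}$. ∎

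Let $\pi:Q\to\mathbb R^N$ forget the last coordinate, and set $m=4n+2$. Let $A_1=Q$, let $A_2,\dots,A_{4n+1}$ be the preimages under $\pi$ of the basic sets of $H(n,\Phi)$, and let $A_m=Q\cap\{u_0=\lambda\}$. Write $X_\lambda$ for the resulting set $X(A)$.

This is a compact real algebraic subset of $\mathbb R^{2n+5}$. If $\Phi$ has $s$ elements, its description uses one polynomial for $Q$, $2n+2ns$ for the basic sets, one for $A_m$, $4n+3$ for the spheres and $4n+3$ for the circles. So $X_\lambda$ has format
$$
(2n+5,\ \ 2ns+10n+8,\ \ d+1).
$$
The parameter occurs only in the polynomial $u_0-\lambda$.

**Proposition 3.2:** *Suppose that $F(n,\Phi)$ is finite and has at least $M$ points with $|u_0|<1$. Then*

1. *each $X_\lambda$ has at least $M$ rigid points;*
2. *the sets $X_\lambda$ with $-1<\lambda<1$ have at least $M/\bigl(2\,(4n+3)!\bigr)$ homeomorphism types.*

*Proof:* Let $\tau$ be the expression for $F$ in Proposition 1.2 (1), and set
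$$
Z=\tau(A_2,\dots,A_{4n+1})\subseteq Q.
$$
This set does not depend on $\lambda$. The map $\pi$ takes each of the two open hemispheres homeomorphically onto the open unit ball. By Fact 0.1, $Z$ agrees with $\pi^{-1}(F)$ on both hemispheres. Also, $Z$ lies in $\pi^{-1}(L_0)$, which meets the equator in two points. Therefore $Z$ is finite, and $u_0$ takes at least $M$ values in $(-1,1)$ on $Z$.

By Lemma 3.1, an isotopy of $X_\lambda$ restricts to an isotopy of $Q\times\{o\}$ that preserves each $A_i$. It then preserves the finite set $Z\times\{o\}$, and so it fixes this set pointwise. This proves (1).

For (2), consider those $\lambda\in(-1,1)$ that are not values of $u_0$ on $Z$. The set $Q\setminus A_m$ has two components, given by $u_0<\lambda$ and $u_0>\lambda$. Let $a(\lambda)$ be the number of points of $Z$ in the first one. The function $a$ takes at least $M+1$ values, so
$$
b(\lambda)=\min\{a(\lambda),\ |Z|-a(\lambda)\}
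$$
takes at least $M/2$ values. Let $\Lambda$ contain one parameter for each value of $b$.

Let $\lambda,\mu\in\Lambda$, and suppose that a homeomorphism $X_\lambda\to X_\mu$ preserves each plate. By Lemma 3.1 and Fact 0.1, it induces a homeomorphism of $Q$ that preserves $Z$ and takes $\{u_0=\lambda\}$ onto $\{u_0=\mu\}$. Then $b(\lambda)=b(\mu)$, so $\lambda=\mu$. There are $4n+3$ plates. As in the last paragraph of the proof of Theorem 2.4, each homeomorphism type occurs for at most $(4n+3)!$ elements of $\Lambda$. ∎

**Theorem 3.3:** *Let $k\ge7$, $s\ge12k$ and $d\ge2$. Set*
$$
n=\Bigl\lfloor\frac{k-5}2\Bigr\rfloor,\qquad M=\Bigl(\frac{sd}{4k}\Bigr)^{2^n}.
$$
*There is a set of format $(k+1,s,d)$ whose fibers $X_\lambda\subseteq\mathbb R^k$ over the last coordinate are compact algebraic sets with the following properties.*

1. *Every simplicial complex homeomorphic to some $X_\lambda$ has at least $M$ vertices.*
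2. *In every Whitney stratification of any $X_\lambda$, the zero-dimensional strata contain at least $M$ points.*
3. *The $X_\lambda$ have at least $M/\bigl(2\,(4n+3)!\bigr)$ homeomorphism types.*

*For large $k$, all three bounds are $(sd)^{2^{\Omega(k)}}$.*

*Proof:* Set $d_0=d-1$ and $s_0=\lfloor(s-10n-8)/(2n)\rfloor$. Then $d_0\ge d/2$ and $s_0\ge s/k-6\ge s/(2k)$. Choose $\Phi$ by Lemma 1.3 (3) for $s_0$ and $d_0$. The sets $X_\lambda$ have format $(2n+5,s,d)$.

If $k=2n+6$, let $z$ be the additional coordinate. Add the equation $z=0$, and use $s-1$ in place of $s$ in the definition of $s_0$. The estimate $s_0\ge s/k-6$ still holds.

Now $(s_0d_0)^{2^n}\ge M$, so (1), (2) and (3) follow from Proposition 3.2 and Fact 0.3.

For the last statement, set $x=sd/(4k)$. Then $x\ge6$, so $sd=4kx\le x^{3+\log_2k}$. Hence
$$
M\ge(sd)^{2^n/(3+\log_2k)}.
$$
Also, $2\,(4n+3)!\le M^{1/2}$ for all large $n$. ∎

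A finite regular cell complex has a triangulation with one vertex for each cell. So the bound in (1) also holds for the number of cells in any regular cell decomposition.

**Theorem 3.4:** *There is a constant $c>0$ with the following property. For every large $k$ there is a polynomial $P\in\mathbb Z[x_1,\dots,x_k,\lambda]$ of degree at most four, with coefficients of absolute value $k^{O(1)}$, such that the sets*
$$
\{x\in\mathbb R^k\mid P(x,\lambda)=0\},\qquad\lambda\in\mathbb R,
$$
*are compact, have at least $2^{2^{ck}}$ homeomorphism types, and have no triangulation with fewer than $2^{2^{ck}}$ vertices.*

*Proof:* Take $\Phi=\{3y-1,3y+1\}$. By Lemma 1.3 (2), Proposition 3.2 applies with $M=2^{2^n}$.

The set $X_\lambda$ is obtained by $O(n)$ unions and intersections from the zero sets of $O(n)$ polynomials of degree at most two. These polynomials have integer coefficients of size $O(n^2)$. Introduce a new variable equal to each of them. For each union of zero sets $\{z'=0\}$ and $\{z''=0\}$, introduce a variable $z=z'z''$. For each intersection, introduce a variable $z=z'^2+z''^2$. Finally, set the variable that belongs to all of $X_\lambda$ equal to zero.

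By Fact 0.4, these $O(n)$ equations of degree at most two, in $O(n)$ variables, define a set homeomorphic to $X_\lambda$. Choose the largest $n$ for which there are at most $k$ variables, and set any remaining variables equal to zero. Let $P$ be the sum of the squares of all the equations. Since $n=\Omega(k)$, Proposition 3.2 and Fact 0.3 finish the proof. ∎

In particular, no algorithm can write down a triangulation of every compact semi-algebraic set in singly exponential time. All the sets used here are singular, so the question for smooth algebraic sets is not decided by this paper. Nor do we determine the best constant in the second exponent.
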